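\documentclass[11pt,a4paper]{report}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[chapter]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\B}{\mathbb B}
\newcommand{\TT}{\mathbb T}\newcommand{\EE}{\mathbb E}
\newcommand{\V}{\mathcal V}\newcommand{\M}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}\newcommand{\PP}{\mathbf P}
\newcommand{\fs}{\mathfrak s}\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ev}{ev}

\title{Higher Green's functions and the\\ Gross--Zagier formula in all weights}
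\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Higher Green's functions are the archimedean part of the height pairing of CM cycles with coefficients in a local system on a Shimura curve. For cycles with multiplication by a given CM field we determine this pairing completely. It is a sum over Hilbert cusp forms, each of which contributes a central derivative of a Rankin--Selberg $L$-function times a product of local toric integrals. The totally real field, the weights and the ramification are arbitrary, the curve need not be compact, and the cycles may meet. It follows that the CM cycles, modulo the kernel of the height pairing, form a semisimple Hecke module without multiplicities, whose constituents correspond to the $L$-functions with a simple central zero. The self-intersections and the local heights at bad primes are never computed. We show that the errors they could cause are independent of the weight, and in weight two the Jacobian forces these errors to vanish.
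\end{abstract}

\chapter*{Introduction}

Let $\Gamma\subset PSL_2(\Z)$ be a congruence subgroup and $m>1$ an integer. The higher Green's function $G_m$ on the square of the modular curve has Laplace eigenvalue $m(1-m)$ in each variable, is logarithmically singular on the diagonal, and decays at the cusps. Gross and Zagier found its CM values in the Fourier coefficients of a form of weight $2m$ which represents central derivatives of $L$-functions, and they made two predictions \cite[Ch.~V]{GZ}.

The first is that, once the cusp forms are removed, these values are algebraic multiples of logarithms of algebraic numbers. Mellit \cite{Mel} established this for $\Gamma=PSL_2(\Z)$, $m=2$ and one argument equal to $\sqrt{-1}$, by realizing the Green's function as the regulator of a family of higher Chow cycles. It is now a theorem \cite{BEY,Li,BLY}.

The second prediction is the source of the first, and says what happens when cusp forms are present. In its natural generality it reads as follows.

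\begin{conjecture}
The height pairing of CM cycles with coefficients in a local system is a sum over cusp forms, and each cusp form contributes a central derivative of a Rankin--Selberg $L$-function.
\end{conjecture}

We prove this with an exact formula. Let $F$ be a totally real field with ring of ad\`eles $\A$, and $E/F$ a CM extension with quadratic character $\eta$. Let $\B$ be a quaternion algebra over $\A$ which contains $\A_E$ and is ramified at an odd number of places, among them all the real ones. Write $\B^1$ for its elements of norm one. For each $v\mid\infty$ fix an isomorphism $E_v\cong\C$ and integers $a_v,b_v\ge0$, and put $k_v=a_v+b_v+2$.

These data define a tower of unitary Shimura curves over $E$ and a local system $\V$ on it. Each $\varphi\in C_c^\infty(\B_f^1)$ defines a CM cycle $Z(\varphi)$ with coefficients in $\V$. The Galois average of a base CM point is a cycle $\PP$ with coefficients in $\V^\vee$. Our object is the height
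\[
H(\varphi)=\langle Z(\varphi),\PP\rangle .
\]
Hecke operators reduce the pairing of any two of these cycles to this one. Precise definitions are in Chapter~\ref{ch:heights}.

By a \emph{pair} $(\sigma,\chi)$ we mean a unitary cuspidal representation $\sigma$ of $GL_2(\A)$, holomorphic of weight $(k_v)$, and a Hecke character $\chi$ of $E$ which restricts on $\A^\times$ to the central character of $\sigma$ and satisfies $\chi_v(z)=(z/|z|)^{b_v-a_v}$ for $v\mid\infty$. The pairs $(\sigma,\chi)$ and $(\sigma\otimes\nu,\chi\cdot\nu\circ N_{E/F})$ are called equivalent. We put $L(s,\sigma,\chi)=L(s,\sigma_E\otimes\chi^{-1})$. All $L$-functions are written without gamma factors. Let $\sigma_v^\B$ be the Jacquet--Langlands transfer of $\sigma_v$ to $\B_v^\times$, or zero if there is none. With the measures of Section~\ref{notations}, put
\begin{gather*}
\alpha_v(\varphi_v)=\int_{E_v^\times/F_v^\times}\chi_v(\lambda)^{-1}
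\tr\bigl(\sigma_v^\B(\lambda)\,\sigma_v^\B(\varphi_v)\bigr)\,d\lambda,\\
\alpha_v^\natural=\frac{L_v(1,\eta)^2L_v(1,\sigma,\ad)}{L_v(\frac12,\sigma,\chi)}\,\alpha_v .
\end{gather*}
Let $\Sigma(\sigma,\chi)$ be the set of finite places where $\alpha_v$ is identically zero. If it is empty, the root number is $-1$. Conversely, every pair with root number $-1$ has $\Sigma(\sigma,\chi)=\varnothing$ for exactly one $\B$.

\begin{thm*}
Suppose that not all $k_v$ equal $2$. Then for every $\varphi=\otimes\varphi_v\in C_c^\infty(\B_f^1)$,
\[
H(\varphi)=\prod_{v\mid\infty}\frac{8\pi^3}{k_v-1}\;
\sum_{(\sigma,\chi)}\frac{L'(\frac12,\sigma,\chi)}{2^{\beta}\,L(1,\eta)^2\,L(1,\sigma,\ad)}
\prod_{v\nmid\infty}\alpha_v^\natural(\varphi_v).
\]
The sum is over the equivalence classes of pairs with $\Sigma(\sigma,\chi)=\varnothing$, and has finitely many non-zero terms. Here $\beta=3$ if $\sigma\cong\sigma\otimes\eta$, and $\beta=2$ otherwise.
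\end{thm*}

The case where all $k_v$ equal $2$ is the theorem of Yuan, Zhang and Zhang \cite{YZZ}. Each pair in the sum determines an irreducible representation $\Pi_{\sigma,\chi}$ of the finite ad\`elic unitary group $G_f$ (Lemma~\ref{lem:alpha}).

\begin{cor}\label{cor:module}
Let $\mathcal Z$ be the $G_f$-module of all cycles $Z(\varphi)$, and $\mathcal N\subset\mathcal Z$ the kernel of the height pairing with the dual CM cycles. Then
\[
\mathcal Z/\mathcal N\;\cong\;
\bigoplus_{\Sigma(\sigma,\chi)=\varnothing,\ L'(\frac12,\sigma,\chi)\ne0}\Pi_{\sigma,\chi},
\]
with one summand for each equivalence class. In particular $\mathcal Z/\mathcal N$ is admissible, semisimple and without multiplicities.
\end{cor}

\begin{cor}\label{cor:relation}
Let $h$ be an element of the Hecke algebra of $G_f$ which annihilates every $\Pi_{\sigma,\chi}$. Then $H(h\varphi)=0$. If $h\varphi$ takes algebraic values, the sum over $v\mid\infty$ of the values of the higher Green's function of $\PP$ on $Z(h\varphi)$ is a $\overline\Q$-linear combination of logarithms of primes, with coefficients given by intersection numbers.
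\end{cor}

Much was known before. Brylinski \cite{Bry} defined the pairing, following a suggestion of Deligne. Over $\Q$ and under the Heegner hypothesis, the formula is due to Zhang \cite{Zha} for class group characters, and to Lilienfeldt and Shnidman \cite{LS} for unramified characters of infinite order. Qiu \cite{Qiu} treated modular curves of any level, with $\chi$ of finite order and trivial central character, and proved semisimplicity in that setting. The preprint \cite{EW} concerns parallel even weight under a hypothesis of Heegner type. Disegni \cite{Dis} obtained a $p$-adic formula in all weights by interpolation from weight two.

The closest work is that of Liu \cite{Liu26b}, based on his archimedean computation \cite{Liu26a}. He works on compact unitary Shimura curves, with arbitrary weights and ramification. For test functions in a special subspace he identifies the heights with a doubling kernel, and he deduces that a non-zero central derivative produces a non-zero cycle. His inner product formula for general test functions is conditional on a modularity conjecture, and he states admissibility and semisimplicity of the module of cycles as a conjecture. Our theorem holds unconditionally for every test function, so it covers cycles that meet. It includes the non-compact curves, and it shows that no other representations contribute to the height. Corollary~\ref{cor:module} requires all of this. We do not prove that the cycles in $\mathcal N$ are rationally equivalent to zero, or that the pairing is positive.

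The method is as follows. We compare $H(\varphi)$, place by place, with the first Fourier coefficient $A$ of the holomorphic projection of a derivative of the kernel of \cite{YZZ}. The result has the shape
\[
H=A-(\text{theta terms at the bad primes})+(\text{degenerate terms}).
\]
The usual procedure is to choose the test function so that the degenerate terms disappear, and to discard the theta terms by projecting to one representation. Instead we show that both are built from local data that do not depend on the weight. In weight two, $H$ is a N\'eron--Tate height, so it has a finite spectral expansion of a known kind. This forces the local data to cancel, and they then cancel in every weight.

The appearance of theta series at bad primes is an idea of \cite{YZZ}. The use of modularity to control degenerate terms goes back to Yuan and Zhang \cite{YZ}. Our local character identity is proved in the manner of \cite{SV,GW}, and our density lemma is a form of the Poincar\'e series argument of \cite{PS,SV}.

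There are four chapters. The first computes $A$ in two ways, the second computes the local heights, the third removes the error terms, and the fourth gives examples.

\tableofcontents

\chapter{Modular forms}

This chapter is analytic. Section~\ref{local} identifies certain local Rankin--Selberg integrals with the $\alpha_v$. Section~\ref{kernel} defines the number $A$ and expands it over cusp forms, and Section~\ref{fourier} expands it over the places of $F$. Throughout the paper the weight with all $k_v=2$ is allowed as an auxiliary case, and is called \emph{weight two}.

\section{Notations}\label{notations}

Let $q$ be the reduced norm. Write $\B=\A_E\oplus\A_Ej$ orthogonally, and for $x=x_1+x_2j$ put $t(x)=q(x_2j)$. Thus $t(x)=1-x_1\bar x_1$ on $\B^1$. The unitary group of the hermitian $\A_E$-module $\B$ is
\[
G=\{(\lambda,b)\in\A_E^\times\times\B^\times:\lambda\bar\lambda=q(b)\}/\A^\times,
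\qquad (\lambda,b)\,x=\lambda xb^{-1}.
\]
It acts transitively on $\B^1$. We denote the stabilizer of $1$ by $T$ and the centre by $C$. Both come from the torus $E^1$ of elements of norm one: $T$ multiplies $x_2$, and $C$ multiplies $x$ on the left.

If $v$ does not split in $E$, changing the invariant of $\B$ at $v$ gives a quaternion algebra $B^{(v)}\supset E$ over $F$, with unitary group $G^{(v)}$. We identify it with $\B$ away from $v$, compatibly with $E$. The analogue of $\alpha_v$ for $B^{(v)}_v$ is written $\alpha'_v$.

Let $\psi$ be the standard character of $\A/F$. The additive groups $F_v,E_v,\B_v$ have self-dual measures. The multiplicative groups have the measures $dy/|y|$, $d\lambda/|\lambda\bar\lambda|$ and $db/|q(b)|^2$, without convergence factors. Fibres of the norms, and quotients by $F_v^\times$, have the quotient measures. At a real place
\[
\vol(E_v^1)=\vol(E_v^\times/F_v^\times)=2\pi,\qquad \vol(\B_v^1)=4\pi^2 .
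\]
The compact groups $[T]=T(F)\backslash T(\A)$ and $[C]$ have volume $1$, which is half their Tamagawa measure.

Let $V^\vee$ be the tensor product over $v\mid\infty$ of the spaces of harmonic polynomials of degree $a_v$ in $(x_1,x_2)$ and degree $b_v$ in $(\bar x_1,\bar x_2)$. Let $V$ be its dual. The $T$-invariant line in $V^\vee$ is spanned by $p=\prod p_v$, where
\[
p_v(x)=p_v(x_1,t)=\sum_i(-1)^i\binom{a_v}{i}\binom{b_v}{i}x_1^{a_v-i}\bar x_1^{\,b_v-i}\,t^i,
\qquad t=t(x).
\]
The same formula defines $p$ on each $B^{(v)}$.

We always write $\varphi$ as the restriction of a Schwartz function $\Phi$ on $\B_f$. At the real places we put $\varphi_v=p_v$ and $\Phi_v=p_ve^{-2\pi q}$. Let $U=\prod U_v\subset G_f$ be an open compact subgroup which fixes $\Phi$. We take it inside two principal congruence subgroups of large coprime levels. The letter $S$ denotes a finite set of places, containing those above $2$ and $\infty$, outside which $F$, $E$ and $\B$ are unramified, $\Phi_v$ is the characteristic function $\Phi_v^\circ$ of the maximal order $O_{E_v}+O_{E_v}j$, and $U_v$ is its stabilizer.

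Let $\TT^S$ be the product of the spherical Hecke algebras of the groups $G_w\cong GL_2(F_w)$, for $w\notin S$ split in $E$. Let $T_w$ be the double coset of $\mathrm{diag}(\varpi,\varpi^{-1})$, and $\ft_w=T_w-\deg T_w$. In weight two we call $\Phi$ \emph{good} if $\Phi=\ft_{w_1}\ft_{w_2}\Phi'$ for two distinct unramified split places at which $\Phi'$ is spherical. In any other weight every $\Phi$ is called good.

The representation $\sigma$ of a pair is tempered. Indeed $\sigma_E\otimes\chi^{-1}$ is either induced from unitary characters, or cuspidal, regular algebraic and conjugate self-dual, and then \cite{Cara} applies. We use the following results of Tunnell, Saito and Waldspurger, collected in \cite[Ch.~1--2]{YZZ}. The space $\mathrm{Hom}_{E_v^\times}(\sigma_v^\B,\chi_v)$ has dimension at most one, and it is non-zero for exactly one of the two quaternion algebras over $F_v$. The toric integral of matrix coefficients converges, is positive semidefinite, and is non-zero exactly for that algebra. The number of places where that algebra is ramified is odd exactly when the root number is $-1$. Finally, $\alpha_v^\natural=1$ on unramified data.

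\begin{lem}\label{lem:alpha}
\begin{enumerate}
\item For finite $v$, the functional $\alpha_v$ on $C_c^\infty(\B_v^1)$ is non-zero if and only if $\mathrm{Hom}_{E_v^\times}(\sigma_v^\B,\chi_v)\ne0$. For real $v$ we have $\alpha_v(p_v)=8\pi^3/(k_v-1)$.
\item If $\Sigma(\sigma,\chi)=\varnothing$, then $\prod_{v\nmid\infty}\alpha_v^\natural$ factors through an irreducible quotient $\Pi_{\sigma,\chi}$ of $C_c^\infty(\B_f^1)$. It is the only constituent of $\chi\boxtimes(\sigma^\B)^\vee$ with a $T_f$-invariant functional.
\item Let $h\mapsto\hat h(\sigma,\chi)$ be the character of $\TT^S$ on $\chi\boxtimes(\sigma^\B)^\vee$. It determines the class of the pair, and $\hat\ft_w(\sigma,\chi)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $v$ splits, then $\B_v^\times=E_v^\times\B_v^1$. Otherwise $\alpha_v$ is $\vol(E_v^\times/F_v^\times)$ times integration against the diagonal matrix coefficient of a unit $\chi_v$-eigenvector, and this coefficient equals $1$ at the identity. At a real place it is $\bar p_v$, and Schur orthogonality gives the value.

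(2) Let $\ell$ span $\mathrm{Hom}_{E_v^\times}(\sigma_v^\B,\chi_v)$. By multiplicity one, $\alpha_v$ factors through $\varphi_v\mapsto\ell\circ\sigma_v^\B(\varphi_v)$, which is a $G_v$-map to $\chi_v\boxtimes(\sigma_v^\B)^\vee$. The target is semisimple and has only one $T_v$-invariant functional, so the image is irreducible.

(3) The character determines $\sigma_E\otimes\chi^{-1}$ at almost all split places. By temperedness, the inert places do not affect the poles of Rankin--Selberg $L$-functions at $s=1$. So it determines $\sigma_E\otimes\chi^{-1}$. The central character of the latter gives $\chi$ up to $\nu\circ N_{E/F}$, and for fixed $\chi$ we obtain $\sigma$ up to twist by $\eta$. The last assertion follows from temperedness.
\end{proof}

We shall meet two kinds of error terms. For non-split $v$ and a function $f$ on the elements of norm one in $B_v^{(v)}$, the \emph{theta term} of $f$ is
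\[
\Theta_v(f)=\int_{[T]}\ \sum_{x\in B^{(v)},\ q(x)=1}(f\otimes\varphi^v)(\tau^{-1}x)\,d\tau .
\]
Here $\varphi^v$ is the product of the $\varphi_w$ over all places $w\ne v$, including the real ones. We write $\Theta_v^*(f)$ when the terms $x\in E^1$ are omitted.

\begin{defn}\label{def:deg}
A linear form $\fs$ on Schwartz functions on $\B_f$ is \emph{degenerate} if
\[
\fs(\otimes\Phi_v)=\sum_v\fs_v(\Phi_v)\prod_{w\ne v}\Phi_w(1),
\]
where each function $u\mapsto\fs_v(\Phi_v(u\,\cdot))$ on $E_v^1$ has compact support, and for almost all $v$ it vanishes when $\Phi_v=\Phi_v^\circ$. For two quantities depending on the weight and on a good $\Phi$, we write $X\equiv Y$ if
\[
X-Y=\sum_{u\in E^1}p(u)\,\fs(\Phi(u\,\cdot))
\]
for a degenerate $\fs$ \emph{which is independent of the weight}.
\end{defn}

The sum is finite, because $E^1$ is discrete in $C_f$.

\section{Local study of the Rankin--Selberg integral}\label{local}

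Fix a finite place $v$ and a unitary character $\chi_v$. Let $\mu$ be the Plancherel measure on the tempered representations of $GL_2(F_v)$ with central character $\chi_v|_{F_v^\times}$. With our measures the Jacquet--Langlands correspondence preserves formal degrees, so $\mu$ also serves for $\B_v^\times$. We write $\alpha_\sigma$ for $\alpha_v$ when $\sigma=\sigma_v$ varies. Its definition makes sense for functions on any fibre of $q$.

\begin{lem}\label{lem:inversion}
For $y\in F_v^\times$ and $\Psi\in C_c^\infty(q^{-1}(y))$,
\[
\int_{\lambda\bar\lambda=y}\chi_v(\lambda)\Psi(\lambda)\,d\lambda=\int\alpha_\sigma(\Psi)\,d\mu(\sigma).
\]
\end{lem}

\begin{proof}
We may assume $\Psi(-b)=\chi_v(-1)\Psi(b)$, since otherwise both sides vanish. Put $f(zb)=\chi_v(z)^{-1}\Psi(b)$ on the open set $F_v^\times q^{-1}(y)$, and $f=0$ elsewhere. Multiply the Plancherel formula for $f(\lambda)$ by $\chi_v(\lambda)$ and integrate over $E_v^\times/F_v^\times$. The integrals can be interchanged because Harish-Chandra's function is integrable on the torus. In passing from the quotient by $F_v^\times$ to the fibre of the norm, both sides acquire the same factor $|2|_v/2$.
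\end{proof}

Now let $v$ be any place, and let $\omega$ be the Weil representation of $SL_2(F_v)$ attached to $(\B_v,q)$. Put $a(y)=\mathrm{diag}(y,1)$. For $g=a(y)g_1$ with $g_1\in SL_2(F_v)$, define
\[
f_v(g)=|y|\int_{\lambda\bar\lambda=y}\chi_v(\lambda)\,\omega(g_1)\Phi_v(\lambda)\,d\lambda .
\]
This function transforms by $\psi$ under the upper unipotent group $N$, and by $\chi_v$ under the centre. For $g_1$ in a compact set it is $O(|y|^{1-\epsilon})$ near $y=0$ and decreases rapidly at infinity. Let $\delta$ be the function on $GL_2(F_v)$ which is right invariant under the standard maximal compact subgroup and equals $|a/d|^{1/2}$ on an upper triangular matrix with diagonal $(a,d)$. Give the Whittaker model of $\sigma_v$ the norm $\|W\|^2=\int|W(a(y))|^2\,dy/|y|$. Summing over an orthonormal basis, put
\[
J_v(s)=\sum_W W(1)\int_{N\backslash PGL_2(F_v)}f_v(g)\,\overline{W(g)}\,\delta(g)^s\,dg .
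\]
At a real place we multiply this by $e^{2\pi}$. The sum is finite, and $J_v$ is holomorphic near $0$. At finite places $J_v(0)$ and $J_v'(0)$ are continuous in the tempered representation $\sigma_v$.

\begin{lem}\label{lem:J}
We have $J_v(0)=\alpha_v(\varphi_v)$.
\end{lem}

\begin{proof}
Let $v$ be finite. The function
\[
W_\sigma(a(y)g_1)=|y|\,\alpha_\sigma\bigl(\omega(g_1)\Phi_v|_{q^{-1}(y)}\bigr)
\]
lies in the Whittaker model of $\sigma$. This is the local Shimizu correspondence \cite[\S2.2]{YZZ}: its Mellin transforms in $y$ are Godement--Jacquet integrals of $\sigma^\B$, which have the poles and the functional equation of the Hecke integrals of $\sigma$ \cite{JL}. Lemma~\ref{lem:inversion} gives $f_v(g)=\int W_\sigma(g)\,d\mu$. The Plancherel formula for Whittaker functions \cite[\S6.3]{SV} gives
\[
f_v(g)=\int\sum_W\langle f_v,W\rangle\,W(g)\,d\mu(\sigma).
\]
The constant here is $1$, because Fourier inversion shows that the stable integral of $\langle\sigma(n)W,W'\rangle\psi(n)^{-1}$ over $N$ is $W(1)\overline{W'(1)}$. Apply the Bernstein centre to both expansions and evaluate at $g=1$. The centre separates tempered representations, so the two integrands agree almost everywhere. By continuity they agree everywhere.

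Let $v$ be real, $k=k_v$, and let $W$ be the vector of weight $k$ with $W(a(y))=y^{k/2}e^{-2\pi y}$ for $y>0$. Then $f_v=2\pi W$ and $\|W\|^2=\Gamma(k)(4\pi)^{-k}$. The integral of $|W|^2$ over $N\backslash PGL_2(\R)$ is $\pi\,\Gamma(k-1)(4\pi)^{1-k}$. Hence $J_v(0)=8\pi^3/(k-1)$.
\end{proof}

\section{The kernel and its holomorphic projection}\label{kernel}

The Weil representation extends to the pairs $(g,\lambda)\in GL_2(\A)\times\A_E^\times$ with $\det g=\lambda\bar\lambda$, by the rule $\omega(a(\lambda\bar\lambda),\lambda)\Phi(x)=|\lambda\bar\lambda|\Phi(\lambda x)$. With $P_0$ the upper triangular subgroup, and by analytic continuation in $s$, put
\begin{align*}
I(s,g,\lambda)&=\sum_{\gamma\in P_0(F)\backslash SL_2(F)}\delta(\gamma g)^s\sum_{x\in E}\omega(\gamma g,\lambda)\Phi(x),\\
I_\chi(s,g)&=\int_{[C]}\chi(u\lambda)\,I(s,g,u\lambda)\,du .
\end{align*}
We extend $I_\chi$ to $GL_2(\A)$ by left invariance under $GL_2(F)$, and then by zero. For each character of $[C]$ of the right archimedean type we choose one extension $\chi$ as in the definition of a pair. Then $I(s,g,1)=\sum_\chi I_\chi(s,g)$ on $SL_2(\A)$, a finite sum. The symbol $\sum'$ denotes a sum over the pairs $(\sigma,\chi)$ with these chosen $\chi$. It meets each equivalence class once if $\sigma\cong\sigma\otimes\eta$, and twice otherwise.

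Write $\Phi$ as a sum of products $\Phi_1(x_1)\Phi_2(x_2)$. Then $I$ is a sum of products of a theta series and an Eisenstein series. These Eisenstein series are incoherent, so $I(0,g,\lambda)=0$. On a Siegel set, $I'(0)$ and its derivatives are $O(\delta^{2+\epsilon})$.

In weight two with good $\Phi$, the function $I'(0)$ decreases rapidly. Indeed, the only terms which do not are the products of the two constant terms. Each is an Euler product whose normalized factor at $w$, for $s=0$, is a multiple of $\omega(g)\Phi_w(0)$ \cite[\S6.1]{YZZ}. This expression is $G_w$-invariant in $\Phi_w$, so $\ft_w$ kills it. Each product therefore has a double zero.

For a function $f$ of weight $(k_v)$ and $g_y=\mathrm{diag}(y^{1/2},y^{-1/2})\in SL_2(F\otimes\R)$, put
\[
c_f(y)=\prod_{v\mid\infty}y_v^{-k_v/2}e^{2\pi y_v}\int_{F\backslash\A}f(n(b)g_y)\,\psi(-b)\,db .
\]
For holomorphic $f$ this is a constant, which we call the first coefficient. For $\mathbf s=(s_v)$ let $\EE_{\mathbf s}$ be the average in $y$ against the probability density proportional to $\prod y_v^{k_v-2+s_v}e^{-4\pi y_v}$.

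\begin{lem}\label{lem:projection}
Let $f$ be a smooth function on $GL_2(F)\backslash GL_2(\A)$ of weight $(k_v)$, with central character of finite order, all of whose derivatives are $O(\delta^{2+\epsilon})$. Suppose that $f$ is square integrable, or that some $k_v>2$. Then the first coefficient of the projection of $f$ to holomorphic cusp forms is $\lim\EE_{\mathbf s}c_f$. Here the $s_v$ tend to $0^+$ one at a time, beginning with a place of largest weight.
\end{lem}

\begin{proof}
Up to normalization, $\EE_{\mathbf s}c_f$ is the inner product of $f$ with a Poincar\'e series $P_{\mathbf s}$ whose archimedean seed is $\prod y_v^{k_v/2+s_v}e^{-2\pi y_v}$. When all $k_v/2+s_v>1$, this series converges absolutely and is $O(\delta^{-\epsilon'})$ for some $\epsilon'>0$. If $k_v>2$ we can put $s_v=0$. Then $P_{\mathbf s}$ is bounded and holomorphic at $v$, hence cuspidal, and we may replace $f$ by its cuspidal projection. So we may assume $f\in L^2$.

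Let $\Delta_v\ge0$ be the lowering operator at $v$ followed by its adjoint. Differentiating the seed gives
\[
\bigl(\Delta_v+s_v(s_v+k_v-1)\bigr)P_{\mathbf s}=4\pi s_v\,P_{\mathbf s+e_v},
\]
where $e_v$ is the $v$-th unit vector. By the spectral gap for congruence subgroups, $0$ is isolated in the spectrum of $\Delta_v$. Hence the part of $P_{\mathbf s}$ orthogonal to $\ker\Delta_v$ tends to zero with $s_v$. In the limit, $f$ is thus replaced by its projection to $\ker\Delta_v$, for which $c_f$ does not depend on $y_v$. Repeat this at every real place.
\end{proof}

Let $A(\Phi)$ be the sum over $\chi$ of the first coefficients of the holomorphic projections of $I_\chi'(0)$. For a pair $(\sigma,\chi)$ put
\[
\Lambda^S(s)=\frac{L^S(\frac{1+s}2,\sigma,\chi)}{4\,L^S(1,\eta)\,L^S(1+s,\eta)\,L^S(1,\sigma,\ad)} .
\]

\begin{prop}\label{prop:spectral}
We have
\[
A(\Phi)={\sum}'\ \frac{d}{ds}\Big|_{s=0}\Bigl(\Lambda^S(s)\prod_{v\in S}J_v(s)\Bigr).
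\]
The sum is finite. Replacing $\Phi$ by $h\Phi$, with $h\in\TT^S$, multiplies each term by $\hat h(\sigma,\chi)$.
\end{prop}

\begin{proof}
Let $f\in\sigma$ have Whittaker function $W=\prod W_v$. Unfold the sum over $\gamma$ in $\langle I_\chi(s),f\rangle$. The term $x=0$ contributes nothing, since $f$ is cuspidal. Unfolding the sum over $x\in E^\times$ leaves the product of the local integrals of $f_v\overline W_v\delta^s$, times a factor $\frac12$ from the measure on $[C]$. At an unramified place the local integral is
\[
\frac{L_v(\frac{1+s}2,\sigma,\chi)}{\zeta_v(2)\,L_v(1,\eta)\,L_v(1+s,\eta)} .
\]
For the Tamagawa measure, the Rankin--Selberg formula for the norm \cite[\S2.1]{YZZ} is
\[
\|f\|^2=2\,L^S(1,\sigma,\ad)\,\zeta^S(2)^{-1}\prod_{v\in S}\|W_v\|^2 .
\]
Summing over an orthogonal basis of $\sigma$, we find that the $\sigma$-component of $I_\chi(s)$ has first coefficient $\Lambda^S(s)\prod_SJ_v(s)$. The level is bounded independently of $h$, so finitely many $\sigma$ occur.

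Replacing $\Phi$ by $h\Phi$ multiplies this product by a holomorphic function of $s$. By Lemma~\ref{lem:J} its value at $0$ is $\hat h(\sigma,\chi)$. The product itself vanishes at $0$, because $I(0)=0$.
\end{proof}

\section{The first Fourier coefficient}\label{fourier}

The coefficient $c_{I(s)}(y)$ is a sum over $x_1\in E$. The term of $x_1$ involves the Fourier coefficient of index $t=1-x_1\bar x_1$ of the Eisenstein series. Put
\[
M_v(r)=\int_{q(x_2j)=r}\Phi_v(x_1+x_2j),\qquad
M_v(t;s)=\int_{F_v}\delta(w_0n(b))^s\,\widehat M_v(b)\,\psi(-tb)\,db ,
\]
where $w_0$ is the Weyl element and the fibre carries the measure of $E_v^1$. At a real place $\Phi_v$ is to be replaced by $p_ve^{-2\pi y_v(q-1)}$, and $w_0n(b)$ by $w_0n(b)g_y$. For $t\ne0$ the term of $x_1$ is $\prod_v\gamma_vM_v(t;s)$, where $\gamma_v$ is the Weil index of $E_vj$. We have $M_v(t;0)=M_v(t)$. The product of the $\gamma_v$ is $-1$ for $\B$, and $+1$ for each $B^{(v)}$.

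Let $v$ be non-split, and let $x\in B_v^{(v)}$ have norm one, with $x\notin E_v^1$. Then $t(x)$ is not represented by $E_vj\subset\B_v$, and we put
\[
\kappa_v(x)=\frac{2}{\vol(E_v^1)}\,\frac{d}{ds}\Big|_{s=0}M_v(t(x);s).
\]

\begin{lem}\label{lem:kappa}
\begin{enumerate}
\item For finite $v$, the function $\kappa_v$ has bounded support and is locally constant off $E_v^1$. Near $u\in E_v^1$ it equals $-\varphi_v(u)\log|t(x)|_v$ plus a constant.
\item For inert $v\notin S$, with residue field of order $N_v$, it equals $(\mathrm{ord}_v\,t(x)+1)\log N_v$.
\item For real $v$, with $t=t(x)<0$,
\[
\kappa_v(x)=\int_0^\infty p_v(x_1,r)\,e^{-4\pi y_v(r-t)}\frac{dr}{r-t}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
At a finite place,
\[
\delta(w_0n(b))^s=\max(1,|b|)^{-s}=(1-N_v^{-s})\sum_{n\ge0}N_v^{-ns}\,\mathbf 1_{|b|\le N_v^n}.
\]
So the derivative is $\log N_v\sum_nM^{(n)}$, where $M^{(n)}$ is the mean of $M_v$ on the ball $t+\varpi^n\mathfrak d^{-1}$ and $\mathfrak d$ is the different of $F_v$. The sum is finite, since $M_v$ vanishes near $t$.

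For $x_1$ near $u$ and small $r$, the function $M_v(r)$ is $\vol(E_v^1)\varphi_v(u)$ times the characteristic function of one coset of the norms. For small balls containing $0$, two consecutive means therefore add up to $\vol(E_v^1)\varphi_v(u)$. They are equal if $v$ is ramified, and $\mathrm{ord}_v\,t$ has fixed parity if $v$ is inert. The other balls are $t(1+\varpi^iO_v)$ with $i\ge1$, and their means do not depend on $t$. This proves (1). For $v\notin S$ the description holds on all of $O_v$, and the other balls contribute zero. This proves (2).

At a real place $\delta(w_0n(b)g_y)^2=y/(b^2+y^2)$. Away from $0$, the Fourier transform of $-\frac12\log(b^2+y^2)$ is $e^{-2\pi y|r|}/(2|r|)$. Convolving it with $M_v$ gives (3).
\end{proof}

For real $v$, the average of $\kappa_v$ over $y_v$ with parameter $s=s_v$ is
\begin{equation}\label{eq:Q}
\cQ_s(x)=\int_0^\infty\frac{p_v(x_1,r)}{(x_1\bar x_1+r)^{k_v-1+s}}\,\frac{dr}{r-t(x)} .
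\end{equation}
The integral of the absolute value is $O(|x_1|^{-k_v-2s})$ at infinity, so $\Theta_v^*(\cQ_s)$ converges absolutely for $s>0$. At $u\in E_v^1$ we define $\cQ_s(u)$ as the limit of $\cQ_s(x)+p_v(u)\log|t(x)|$, and similarly $\kappa_v(u)$. This gives a meaning to $\Theta_v(\cQ_s)$.

\begin{prop}\label{prop:fourier}
Let $\Phi$ be good. Then
\begin{equation}\label{eq:A}
A(\Phi)\equiv-\sum_{v\ \mathrm{finite,\ non\text{-}split}}\Theta_v^*(\kappa_v)
-\sum_{v\mid\infty}\lim_{s\to0^+}\Theta_v(\cQ_s).
\end{equation}
For a finite non-split $v\in S$ and a locally constant $f$ of compact support,
\begin{equation}\label{eq:theta}
\Theta_v(f)=\tfrac12\,{\sum}'\ \Lambda^S(0)\,\alpha'_v(f)\prod_{w\in S,\ w\ne v}\alpha_w(\varphi_w).
\end{equation}
\end{prop}

\begin{proof}
An element $t\ne0$ fails to be represented by $E_vj$ at an odd number of places, all non-split. Its term has non-zero derivative only if there is exactly one such place $v$. In that case $x_1$ is the first coordinate of an element $x\in B^{(v)}$ of norm one, and $T(F)$ permutes these $x$ simply transitively. The numbers $M_w(t)$ are the orbital integrals of $\varphi_w$ under $T_w$, and $[T]$ has Tamagawa volume $2$. So these terms add up to $-\Theta_v^*(\kappa_v)$.

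It remains to treat $x_1=u\in E^1$, where $t=0$. The constant term of the Eisenstein series is the sum of the section and of its intertwining integral. Suppose first that $p=1$. Then the term of $u$ is
\[
Y^{s/2}\Phi(u)+Y^{-s/2}W_0(s),\qquad Y=\prod y_v,
\]
where $\Phi(u)$ is the value of the finite component, and $W_0(0)=-\Phi(u)$. The function $W_0(s)$ is a fixed function, holomorphic at $0$, times a product of normalized local factors. These are $1$ on unramified data, and at $s=0$ they are fixed multiples of $\Phi_v(u)$ \cite[\S6.1]{YZZ}. By the product rule, $W_0'(0)=\fs_0(\Phi(u\,\cdot))$ with $\fs_0$ degenerate.

In general write $p_v(u,r)=p_v(u)(1+m_v(r))$, with $m_v(0)=0$. The local intertwining integral of the summand $1$ has value $\pi\gamma_v$ at $s=0$. That of $m_v$ converges absolutely and vanishes at $s=0$. As in Lemma~\ref{lem:kappa}, its derivative is $\pi\gamma_v\int m_v(r)e^{-4\pi y_vr}dr/r$. So the derivative of the term of $u$ is
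\[
p(u)\Bigl(\fs_0(\Phi(u\,\cdot))+\Phi(u)\sum_{v\mid\infty}\Bigl(\log y_v-\int_0^\infty m_v(r)e^{-4\pi y_vr}\frac{dr}r\Bigr)\Bigr).
\]
On the other hand, the expansion of the exponential integral gives
\[
-\kappa_v(u)=p_v(u)\Bigl(\log y_v+\log4\pi-\Gamma'(1)-\int_0^\infty m_v(r)e^{-4\pi y_vr}\frac{dr}r\Bigr).
\]
Thus the terms $u\in E^1$ complete each archimedean $-\Theta_v^*(\kappa_v)$ to $-\Theta_v(\kappa_v)$, up to a degenerate form which does not depend on the weight. Now apply Lemma~\ref{lem:projection}. The average commutes with the regularization by dominated convergence. This proves \eqref{eq:A}.

For \eqref{eq:theta}, form the kernel for $B^{(v)}$ from any Schwartz extension of $f$, and take its value at $s=0$. The signs are now $+1$, so the same computation gives $c_{I(0)}=2\Theta_v(f)$. Lemma~\ref{lem:projection}, the proof of Proposition~\ref{prop:spectral} and Lemma~\ref{lem:J} give the spectral side.
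\end{proof}

\chapter{Heights and Green's functions}\label{ch:heights}

We recall the geometry of the curves in Section~\ref{curves}, and define the height in Section~\ref{heights}. The last two sections compare each local height with the corresponding term of \eqref{eq:A}.

\section{Shimura curves and CM cycles}\label{curves}

The group $G$ defines a tower of curves $X_U$ over $E$, with a right action of $G_f$. The curves are proper unless $F=\Q$ and $\B_f$ is split. There is a point $P$ of the tower with stabilizer $T(F)C(F)$, and the Galois group of $E$ acts on the points $Pg$ through left translation of $g$ by $T_f$.

The representation $V$ gives a variation of Hodge structure of weight zero at each complex place. After a choice of $\overline\Q_\ell\cong\C$ it also gives an $\ell$-adic local system. We denote all of these by $\V$. We equip the point $Pg$ with the translate by $g$ of the vector ``evaluation at $1$'' in $V$, and write $[Pg]$ for the result. Using $p\in V^\vee$ instead gives $[Pg]^\vee$. The cycles
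\[
Z(\varphi)=\sum_{g\in T(F)\backslash G_f/U}\varphi(g^{-1}1)\,[Pg],\qquad
\PP=\int_{[T]}[P\tau]^\vee\,d\tau
\]
are finite sums, defined over $E$. The first is compatible with pull-back in the tower and with Hecke operators. The second is compatible with push-forward. By a dual CM cycle we mean a combination of Hecke translates of $\PP$.

The geometric components of $X_U$ are the connected Shimura curves of $\B^1$. So the following facts are those known for quaternionic Shimura curves \cite{Car,BZ}. We state them in the form used in \cite[Ch.~3 and~8]{YZZ}; see \cite{Liu11} for the unitary language. Let $w$ be a place of $E$ above $v$. At finite places we work over a sufficiently large finite extension of the completed maximal unramified extension of $E_w$, and $\ell$ is different from the residue characteristic.

\begin{enumerate}
\item[(a)] If $v$ is real, then $X_U(\C)=G^{(v)}(F)\backslash\mathbb D\times G_f/U$. Here $\mathbb D$ is the disc of positive lines in $B_v^{(v)}$, and $P$ corresponds to the line through $1$.

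\item[(b)] If $\B_v$ is split, then $X_U$ has a normal model, finite over a smooth model. On both, the tower of levels prime to $v$ is \'etale away from the cusps, and the smooth models have smooth compactifications. Hecke correspondences extend to finite correspondences. The points $Pg$ do not meet the cusps.

\item[(c)] Let $v$ split in $E$. Then $Pg$ and $P$ have the same reduction in the tower of levels prime to $v$ only if $g\in T(F)C(F)N_wK_v$. Here $K_v$ is a maximal compact subgroup of $G_v$, and $N_w$ is the unipotent radical of a Borel subgroup containing $T_vC_v$.

\item[(d)] Let $v$ be finite and non-split. There is an open immersion
\[
G^{(v)}(F)\backslash\bigl(\M_{U_v}\times G_f^v/U^v\bigr)\longrightarrow X_U^{\mathrm{an}},
\qquad (P_vg_v,g^v)\mapsto Pg .
\]
The curve $\M_{U_v}$ consists of components of a Lubin--Tate space if $\B_v$ is split. Otherwise it consists of components of a Drinfeld space, and the immersion is an isomorphism. The group $G_v^{(v)}$ acts continuously on the left, and $G_v$ acts on the tower on the right. We have $\gamma P_v=P_v\gamma$ for $\gamma\in T_vC_v$, and $\gamma P_vg=P_v$ only if $\gamma\in T_vC_v$ and $\gamma g\in U_v$. There is an \'etale $G_v^{(v)}$-equivariant period map to the projective line of $B_v^{(v)}$, which sends $P_v$ to a fixed point of $T_v$. The system $\V$ is the one attached to the representation $V$ of $G^{(v)}(F)$.

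\item[(e)] If $v\notin S$ is inert, then $\gamma P_v$ and $P_v$ meet with multiplicity $\frac12(\mathrm{ord}_v\,t(\gamma1)+1)$ over the unramified base \cite{Gro}.
\end{enumerate}

In the Drinfeld case we normalize Drinfeld's formal model in $\M_{U_v}$ and take the minimal resolution. Over a large base this is a regular semistable model, and it is equivariant. The group $G_v^{(v)}$ acts properly and cocompactly on its dual graph $\mathcal T$. Its quotients are models of the $X_U$ for all $U^v$.

\section{The height pairing}\label{heights}

Suppose that the weight is not two, and let $D$ be a dual CM cycle. At each place $w$ of $E$ we define a \emph{Green's function} $g_w$ of $D$, with values in $\V^\vee$.

At a complex place, $g_w$ is the square integrable section of $(\V^\vee)^{0,0}$ which is harmonic for the Hodge metric outside $D$, and which near a point of $D$ is $-\log|z|^2$ times the coefficient of that point, plus a bounded term.

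At a finite place, choose a regular semistable model dominating the one above. Extend $D$ to a divisor $\sum D_i\otimes s_i$ away from the cusps, with $s_i\in H^0(D_i,\V^\vee)$. We require its class in $H^2_c(Y,\V^\vee)$ to vanish for every component $Y$ of the special fibre. If $f_i$ is a local equation of $D_i$ at the reduction of $Q$, put $g_w(Q)=-\sum_i\log|f_i(Q)|_w\,s_i$.

\begin{lem}\label{lem:green}
The functions $g_w$ exist and are unique. If $\B_v$ is split, then $g_w$ is given by Mumford's intersection number on the normal model of \textup{(b)}, times the coefficients of $D$.
\end{lem}

\begin{proof}
The monodromy is Zariski dense in the derived group, so $\V^\vee$ has no flat sections, even on a finite cover. At a complex place the Laplacian $d^*d$ is therefore injective. It is invertible if the curve is compact. Otherwise $F=\Q$ and $k_v>2$, and the Higgs field bounds it below by a positive constant.

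Let $\B_v$ be split. A component of the special fibre which dominates one of the smooth model has monodromy of finite index. So $H^0$ and $H_c^2$ vanish on it. The other components are contracted to points of the normal model, and $\V^\vee$ is constant on each contracted fibre. Their intersection matrix is negative definite, and the required extension is Mumford's pull-back.

Let $\B_v$ be ramified. Then $\V^\vee$ comes from a local system on the dual graph. It is unitary, because $G^{(v)}$ is definite. The negative of the intersection matrix is the Laplacian of this local system, which is invertible since there are no flat sections.
\end{proof}

Fix once and for all a level $U_0$, containing all the $U$ we use, and a rational function $z$ on $X_{U_0}$ over $E$ with simple zeros along $\PP$. At a point of $\PP$ we define the value of its Green's function by adding $\log|z|_w$ times the coefficient and passing to the limit, as in \cite[II.5]{GZ}. For $D=\PP$ put
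\[
i_w(\varphi)=g_w(Z(\varphi)),\qquad H(\varphi)=\langle Z(\varphi),\PP\rangle=-\sum_wi_w(\varphi).
\]
The same definition, with a function $z$ adapted to $D$, gives $\langle Z(\varphi),D\rangle$. By the product formula it is independent of $z$. By uniqueness, Green's functions commute with pull-back and push-forward in the tower. So $H(\varphi)$ is independent of $U$, and Hecke operators are adjoint to their transposes.

\begin{rem}
This is Brylinski's pairing \cite{Bry}, relative to $E$ and with the sign of the N\'eron--Tate height. The system $\V$ occurs in the cohomology of an abelian scheme over $X_U$, and our cycles come from algebraic cycles in its fibres. For the comparison with the Beilinson--Bloch height of those cycles see \cite{Bry,Zha,LS,Liu26b}. We do not use that comparison.
\end{rem}

In weight two, $\PP$ has non-zero degree, and we must allow a curvature. At complex places we take it to be a locally constant multiple of the hyperbolic measure. Where $\B_v$ is split we use Mumford's intersection number. Where $\B_v$ is ramified we take it to be uniform on the vertices of each connected component of the dual graph. This leaves locally constant ambiguities in $g_w$. They do not matter for good $\Phi$, because $Z(\varphi)$ then has degree zero on every geometric component.

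\section{Archimedean study of Green's functions}

The regular terms below are treated in \cite{Liu26a} in the language of the doubling method. We give a direct argument, which also covers the singular terms.

\begin{prop}\label{prop:arch}
For $v\mid\infty$ and good $\Phi$ we have $i_v(\varphi)\equiv\lim_{s\to0^+}\Theta_v(\cQ_s)$.
\end{prop}

\begin{proof}
Put $k=k_v$. Evaluate the $v$-th factor of a section of $(\V^\vee)^{0,0}$ at the unit vectors of the positive line. This identifies such sections with functions $f$ on the hyperboloid $q=1$ in $B_v^{(v)}$ which satisfy $f(ux)=p_v(u)f(x)$ and take values in the other factors of $V^\vee$. Let $\square$ be the wave operator of $q$. On $T$-invariant functions it is $\partial_{x_1}\partial_{\bar x_1}+\partial_t\,t\,\partial_t$. For homogeneous $f$,
\begin{equation}\label{eq:box}
\square(q^cf)=q^c\,\square f+c\,(c+1+\deg f)\,q^{c-1}f .
\end{equation}
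By Kuga's formula \cite{Zuc}, $d^*d$ is the Casimir operator shifted by its eigenvalue on $V$. Up to a positive constant it is therefore the operator $\Delta$ obtained by extending $f$ with degree $k-2$ and applying $\square$. By \eqref{eq:box}, degree $-k$ gives the same operator.

Let $K_s=p_v(x_1,r)(x_1\bar x_1+r)^{1-k-s}$ and $\nu=s(s+k-1)$. Since $p_v$ is harmonic, \eqref{eq:box} gives $\square K_s=\nu K_{s+1}$ in the variables $(x_1,r)$. Moreover
\[
\partial_t\,t\,\partial_t\,\frac1{r-t}=\frac{r+t}{(r-t)^3}=\partial_r\,r\,\partial_r\,\frac1{r-t}.
\]
Integrating by parts in \eqref{eq:Q}, we get $\square\cQ_s=\nu\cQ_{s+1}$. Formula \eqref{eq:Q} is homogeneous of degree $-k-2s$. So on the hyperboloid
\[
(\Delta+\nu)\cQ_s=\nu\,\cQ_{s+1}.
\]
Near $u\in E_v^1$ the function $\cQ_s$ is $-p_v(u)\log|t|$ plus a continuous function.

Let $\mathcal G_s$ be the Poincar\'e series of $\cQ_s\otimes\prod_{v'\ne v}p_{v'}$ centred at $\PP$. It has the same singularities as $g_v$, and is bounded away from them. Hence
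\[
\mathcal G_s-g_v=\nu\,(\Delta+\nu)^{-1}(\mathcal G_{s+1}-g_v).
\]
In weight two this holds modulo locally constant functions, and $\Delta$ is invertible on their orthogonal complement. The functions $\mathcal G_{s+1}$ are bounded in $L^2$ as $s\to0$. By elliptic regularity, $\mathcal G_s-g_v$ tends to zero locally uniformly.

Unfolding with (a) gives $\mathcal G_s(Z(\varphi))=\Theta_v(\cQ_s)$, except that one side is regularized with $\log|z|^2$ and the other with $\log|t|$. The ratio $|z|^2/|t|$ has a non-zero limit which does not depend on the weight. So the difference comes from a fixed multiple of the degenerate form $\Phi\mapsto\Phi(1)$.
\end{proof}

\begin{rem}
Let $a_v=b_v=m-1$. The substitution $\xi=(x_1\bar x_1-r)/(x_1\bar x_1+r)$ and the orthogonality of Legendre polynomials give $\cQ_0(x)=2Q_{m-1}(2x_1\bar x_1-1)$, with $Q_{m-1}$ the Legendre function of the second kind. So for $F=\Q$ and split $\B_f$ the Green's function of a point is $-G_m$, in the normalization of \cite{Mel}.
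\end{rem}

\section{Non-archimedean study of Green's functions}

We write $(Q\cdot Q')$ for the intersection number on the models of Section~\ref{curves}, taken in Mumford's sense and normalized to be $-\log|f(Q)|_w$ when $f$ is a local equation of $Q'$.

\begin{prop}\label{prop:split}
If $v$ splits in $E$, then $i_w(\varphi)\equiv0$ for $w\mid v$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:green} and (c), a point $Pg$ pairs non-trivially with $P\tau$ only if $g=u^{-1}g_v\tau$ modulo $T(F)$ and $U$, with $u\in E^1$ and $g_v\in G_v$. The coefficients then pair to $p(u)$, and the factor of $\varphi(g^{-1}1)$ away from $v$ is its value at $u$. Hence
\[
i_w(\varphi)=\sum_{u\in E^1}p(u)\,\fs_w(\varphi_v(u\,\cdot))\prod_{v'\nmid v\infty}\varphi_{v'}(u).
\]
Here $\fs_w(\varphi_v)$ is the average over $\tau$ of the sum of $\varphi_v(\tau_v^{-1}g_v^{-1}1)\,(Pg_v\tau\cdot P\tau)$ over the cosets $g_v\tau_vU_v$, with the self-intersection regularized by $z$. This does not involve the weight. By the projection formula it does not depend on $U$.

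The group $N_w$ does not change the first coordinate of $1$. So $\fs_w(\varphi_v(u\,\cdot))$ has compact support in $u$. For $\Phi_v=\Phi_v^\circ$ only the self-intersection remains. It vanishes for almost all $w$, since $z$ is then a local equation on the model.
\end{proof}

\begin{prop}\label{prop:nonsplit}
Let $v$ be finite and non-split. There are locally constant functions $d_n$ $(n\ge0)$ of compact support on the norm one elements of $B_v^{(v)}$ such that, for good $\Phi$,
\[
i_v(\varphi)\equiv\Theta_v^*(\kappa_v)+\sum_{n\ge0}\Theta_v(d_n).
\]
They depend only on $\Phi_v$, on $U_v$ and on the local model. They are invariant under one open subgroup of $G_v^{(v)}$, and they vanish if $v\notin S$. There is $\rho<1$ such that $\alpha'_\sigma(d_n)=O(\rho^n)$, uniformly for tempered $\sigma$.
\end{prop}

\begin{proof}
For $\gamma\in G_v^{(v)}$ put
\[
m(\gamma1)=\sum_{g\in G_v/U_v}\varphi_v(g^{-1}1)\,(\gamma P_vg\cdot P_v).
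\]
The sum is finite, since $T_v$ is compact. By (d) it depends only on $x=\gamma1$. It has bounded support and is locally constant off $E_v^1$.

Near $u\in E_v^1$ exactly one coset $g$ gives a singular term, and its coefficient is $\varphi_v(u)$. The period map is \'etale, and the period of $\gamma P_v$ has a local coordinate of absolute value proportional to $|x_2|_w$, hence to $|t(x)|_v$. So near $u$ the function $m$ is $-\varphi_v(u)\log|t(x)|_v$ plus a constant. By Lemma~\ref{lem:kappa}, the difference $d_0=m-\kappa_v$ extends to a locally constant function of compact support. By (e) and Lemma~\ref{lem:kappa}(2), it is zero for $v\notin S$.

In the uniformization (d), the branches along which $Pg$ meets $P\tau$ are indexed by the $\gamma\in G^{(v)}(F)$ with $\gamma g^v\in\tau^vU^v$. Along such a branch the coefficients pair to $p(\gamma1)$. Summing over $g$ and averaging over $\tau$, we find that the intersection numbers contribute $\Theta_v^*(m)$, together with the regularized terms $x=u\in E^1$. The regularized value of $m$ at $u$, averaged over $\tau$, is
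\[
d_0(u)+\lim_{x\to u}\bigl(\kappa_v(x)+\varphi_v(u)\log|t(x)|_v\bigr)+c_v\,\varphi_v(u),
\]
where the constant $c_v$ compares $|z|_w$ with $|t|_v$. The last two terms depend neither on the weight nor on $U$. For $\Phi_v=\Phi_v^\circ$ their sum is the regularized self-intersection, which vanishes for almost all $v$. So they define a degenerate form. If $\B_v$ is split, the proof is complete, with $d_n=0$ for $n\ge1$.

Let $\B_v$ be ramified. It remains to add the vertical part of $g_w$, which is obtained by inverting the Laplacian $\Delta$ of the dual graph. Choose $c$ larger than twice the largest valency of $\mathcal T$, and put $R=1-\Delta/c$. On the finite quotient graph we have $\Delta^{-1}=c^{-1}\sum R^n$. In weight two this holds on the functions of degree zero, which suffices for good $\Phi$. Let $o_g$ be the vertex of $\mathcal T$ to which $P_vg$ reduces, and $\varpi_0$ a uniformizer of the base. Put
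\[
d_{n+1}(\gamma1)=-c^{-1}\log|\varpi_0|_w\sum_{g\in G_v/U_v}\varphi_v(g^{-1}1)\,R^n(\gamma o_g,o_1),
\]
where $R^n(\cdot,\cdot)$ is the kernel of $R^n$ on $\mathcal T$. The same unfolding shows that the vertical part contributes $\sum_{n\ge1}\Theta_v(d_n)$. These functions are invariant under the stabilizer of $o_1$.

The group $G_v^{(v)}$ is not amenable. So $R$ has norm $\rho<1$ on $\ell^2(\mathcal T)$, by Kesten's criterion. We may view $R$ as a matrix over the Hecke algebra of $G_v^{(v)}$. A tempered representation is weakly contained in the regular one, so $R$ has norm at most $\rho$ in it. Finally, $\alpha'_\sigma$ is integration against a matrix coefficient of such a representation. Hence $\alpha'_\sigma(d_n)=O(\rho^n)$.
\end{proof}

\chapter{Comparison with weight two}

Propositions \ref{prop:fourier}, \ref{prop:arch}, \ref{prop:split} and \ref{prop:nonsplit} show that there is a single degenerate form $\fs$ such that, in every weight and for every good $\Phi$,
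\begin{equation}\label{eq:main}
H(\varphi)=A(\Phi)-\sum_{v}\sum_{n\ge0}\Theta_v(d_{v,n})+\sum_{u\in E^1}p(u)\,\fs(\Phi(u\,\cdot)).
\end{equation}
Here $v$ runs over the finite non-split places in $S$. In this chapter we apply \eqref{eq:main} in weight two. We deduce first that $\fs=0$, and then that the theta terms cancel the unwanted part of $A$.

\section{The Jacobian}

\begin{lem}\label{lem:jacobian}
In weight two, let $\Phi=\ft_{w_1}\ft_{w_2}\Phi'$, with $S$ adapted to $\Phi'$ and $w_1,w_2\notin S$ distinct. Then $h\mapsto H(h\varphi)$, for $h\in\TT^S$, is a finite linear combination of characters $\hat h(\sigma,\chi)$ with $\Sigma(\sigma,\chi)=\varnothing$.
\end{lem}

\begin{proof}
The operator $\ft_{w_1}$ kills the curvature of every Green's function of $\PP$. This is clear for the hyperbolic and the uniform measures. At a place where $\B$ is split, the curvature is carried by the components of the special fibre of the normal model. Above $w_1$ each geometric component has an irreducible fibre. Elsewhere the number of these components in a geometric component stays bounded as the level at $w_1$ grows. The group $SL_2(F_{w_1})$ has no non-trivial finite quotient, so it fixes them.

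Thus $\ft_{w_1}g_w$ is a N\'eron function of the divisor $\ft_{w_1}\PP$ at every place. So $H(h\varphi)$ is the N\'eron--Tate pairing of $hZ(\ft_{w_2}\varphi')$ with $\ft_{w_1}\PP$.

The Hecke algebra acts on the Jacobian, up to isogeny, through its action on holomorphic forms. So the Mordell--Weil groups of the tower, tensored with $\C$, are sums of finite parts of cuspidal representations of weight two, and finitely many of these occur at each level. Each is a constituent of some $\chi\boxtimes(\sigma^\B)^\vee$ \cite{LaS}. The projection of $Z$ to such a constituent is a $G_f$-map from $C_c^\infty(G_f/T_f)$. It vanishes unless the constituent has a $T_f$-invariant functional, which forces $\Sigma(\sigma,\chi)=\varnothing$.
\end{proof}

\section{The degenerate terms}

\begin{prop}\label{prop:szero}
The form $\fs$ is zero.
\end{prop}

\begin{proof}
We work in weight two. Let $\Phi$ be a pure tensor and $\chi$ a character of $E^1\backslash C_f$. Put
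\[
\fs_\chi(\Phi)=\int_{C_f}\chi(u)\,\fs(\Phi(u\,\cdot))\,du,\qquad
\ev_v(\Phi_v)=\int_{E_v^1}\chi_v(u)\Phi_v(u)\,du .
\]
By Definition~\ref{def:deg}, $\fs_\chi$ is a sum of products, in each of which all local factors but one are multiples of $\ev_v$. We first show that $\fs_\chi(\Phi)=0$. This is clear unless $\chi$ is trivial on $C_f\cap U$, which we now assume.

Choose four split places $w_1,\dots,w_4\notin S$. Evaluate the terms $H$, $A$ and $\sum\Theta_v$ of \eqref{eq:main} on $h\ft_{w_1}\ft_{w_2}\Phi$. By Lemma~\ref{lem:jacobian}, Proposition~\ref{prop:spectral} and \eqref{eq:theta}, they are finite combinations of characters of $h\in\TT^S$. So there is a non-zero real polynomial $Q$ such that, for
\[
h_1=\bigl(Q(T_{w_1})\,\ft_{w_1}\ft_{w_2}\bigr)^2,
\]
we have $\sum_{u\in E^1}\fs((hh_1\Phi)(u\,\cdot))=0$ for all $h\in\TT^S$. The central elements of $\TT^S$ generate the finite group $E^1\backslash C_f/(C_f\cap U)$, by Chebotarev's theorem. Hence $\fs_\chi(hh_1\Phi)=0$ for all $h$.

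By Lemma~\ref{lem:inversion}, the value of $\ev_{w_1}\otimes\ev_{w_2}$ on $h_1\Phi^\circ$ is the integral of $\hat h_1$ against a positive measure whose support is the whole unramified tempered spectrum. So it is positive. Rescale $h_1$ so that this value equals the value on $\Phi^\circ$. Construct $h_2$ in the same way from $w_3$ and $w_4$.

The function $(1-h_1)(1-h_2)\Phi$ is killed by $\ev_{w_1}\otimes\ev_{w_2}$ and also by $\ev_{w_3}\otimes\ev_{w_4}$. Every term of $\fs_\chi$ contains one of these two factors. Therefore
\[
0=\fs_\chi\bigl((1-h_1)(1-h_2)\Phi\bigr)=\fs_\chi(\Phi).
\]
Summing over $\chi$, we obtain
\begin{equation}\label{eq:sumu}
\sum_{u\in E^1}\fs(\Phi(u\,\cdot))=0\qquad\text{for all }\Phi .
\end{equation}

It remains to isolate the term $u=1$. Note that $\fs$ kills any pure tensor two of whose factors vanish at $1$. Choose three inert places. At each of them write $\Phi_v=\Phi_v'+\Phi_v''$, where $\Phi_v'$ is supported very near $1$ and $\Phi''_v(1)=0$. This splits $\Phi$ into eight tensors. Those with two factors $\Phi''_v$ are killed by $\fs$. The others have two factors $\Phi'_v$. Since $E_v^1$ is compact at the three places, the $u$ that can contribute to \eqref{eq:sumu} lie in a finite set which does not depend on the decomposition. If the supports are small enough, only $u=1$ contributes. So \eqref{eq:sumu} shows that $\fs$ kills these tensors too.
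\end{proof}

\section{The theta terms}

We can now expand \eqref{eq:main} over pairs, using Proposition~\ref{prop:spectral}, Lemma~\ref{lem:J} and \eqref{eq:theta}. Recall that $\alpha'_v\ne0$ exactly when $v\in\Sigma(\sigma,\chi)$. If $\Sigma(\sigma,\chi)$ has at least two elements, the pair contributes nothing. If it is empty, then $\Lambda^S(0)=0$, and the pair contributes
\begin{equation}\label{eq:good}
(\Lambda^S)'(0)\prod_{w\in S}\alpha_w(\varphi_w).
\end{equation}
If $\Sigma(\sigma,\chi)=\{v\}$, it contributes
\begin{equation}\label{eq:bad}
\Lambda^S(0)\,\mathcal E_v(\sigma_v,\chi_v)\prod_{w\in S,\ w\ne v}\alpha_w(\varphi_w),
\qquad
\mathcal E_v=J_v'(0)-\frac12\sum_{n\ge0}\alpha'_v(d_{v,n}).
\end{equation}

Fix $v$, $\Phi_v$, $U_v$ and the local model. Then $\mathcal E_v$ is a purely local function of $(\sigma_v,\chi_v)$, and it is invariant under twisting. Fix also $\chi_v$. Let $\Omega$ be the space of tempered $\sigma_v$ with $\alpha'_v\ne0$, modulo twist by $\eta_v$. By the uniform bound in Proposition~\ref{prop:nonsplit}, $\mathcal E_v$ is continuous on $\Omega$.

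The character $\chi_v|_{E_v^1}$ extends to a character of $E^1\backslash C_f$. After a local twist we may therefore assume that $\chi_v$ is the component of a Hecke character $\chi^*$ of finite order.

\begin{lem}\label{lem:density}
The components $\sigma^*_v$ of the pairs $(\sigma^*,\chi^*)$ of weight two with $\Sigma(\sigma^*,\chi^*)=\{v\}$ and $L(\frac12,\sigma^*,\chi^*)\ne0$ are dense in $\Omega$.
\end{lem}

\begin{proof}
For a test function $f$ on the norm one elements of $B_v^{(v)}$, put $\hat f(\sigma)=\alpha'_\sigma(f)$. The torus $E_v^\times/F_v^\times$ is compact and multiplicity one holds. So these are the Gelfand transforms of a commutative convolution algebra: that of the functions which are $\chi_v^{-1}$-equivariant on both sides and supported where $q$ is a norm from $E_v$. They form a self-adjoint algebra of continuous functions of compact support on $\Omega$, which separates points and has no common zero.

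At the finite places other than $v$ take $\varphi^v=(\ft_{w_1}\ft_{w_2})^2\,\mathbf 1_K$. Here $K$ is a small open compact subgroup of the norm one elements, maximal at $w_1$ and $w_2$. The $\chi^*$-part of \eqref{eq:theta} expresses the $\chi^*$-part of $\Theta_v(f)$ as $\int\hat f\,d\mu_K$, where $\mu_K$ is a discrete measure supported on the components in the statement. It is positive, because $\alpha_w(\varphi_w)\ge0$, and $L(\frac12,\sigma^*,\chi^*)\ge0$ by Waldspurger's formula \cite{Wal}.

For fixed $f$, the invariants $t(x)\in F$ of the terms of $\Theta_v(f)$ are bounded at all places, so they lie in a finite set. Shrink $K$ at one further place. Eventually only $t=0$ remains, and then Lemma~\ref{lem:inversion} gives
\[
\int\hat f\,d\mu_K=c_K\ev_v(f)=c_K\int\hat f\,d\mu ,
\]
with $c_K>0$ independent of $f$. By positivity and the Stone--Weierstrass theorem, $\mu_K/c_K$ converges vaguely to the Plancherel measure. Its support is all of $\Omega$.
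\end{proof}

\begin{prop}\label{prop:Ezero}
The function $\mathcal E_v$ vanishes on $\Omega$.
\end{prop}

\begin{proof}
Let $(\sigma^*,\chi^*)$ be as in Lemma~\ref{lem:density}. Complete $\Phi_v$ to a function $\Phi'$ with $\alpha_w(\varphi'_w)\ne0$ for all $w\ne v$. Apply \eqref{eq:main} in weight two to $h\ft_{w_1}\ft_{w_2}\Phi'$, and compare the coefficients of the character $\hat h(\sigma^*,\chi^*)$. On the left it is zero, by Lemmas \ref{lem:jacobian} and \ref{lem:alpha}(3). On the right it is a non-zero multiple of $\mathcal E_v(\sigma_v^*,\chi_v)$, by \eqref{eq:bad}; the pair $(\sigma^*\otimes\eta,\chi^*)$ gives the same term. So $\mathcal E_v$ vanishes on a dense set, and it is continuous.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of the Theorem]
Every $\Phi$ is good, so \eqref{eq:main} applies. Its last term vanishes by Proposition~\ref{prop:szero}, and the terms \eqref{eq:bad} vanish by Proposition~\ref{prop:Ezero}. Hence $H(\varphi)$ is the sum $\sum'$ of the terms \eqref{eq:good}. In these,
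\[
(\Lambda^S)'(0)=\frac{(L^S)'(\frac12,\sigma,\chi)}{8\,L^S(1,\eta)^2\,L^S(1,\sigma,\ad)} .
\]
Each class occurs once in $\sum'$ if $\sigma\cong\sigma\otimes\eta$, and twice otherwise. Lemma~\ref{lem:alpha}(1) gives the archimedean factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:module}]
By adjointness, $Z(\varphi)\in\mathcal N$ if and only if $H(g\varphi)=0$ for all $g\in G_f$. By the Theorem and Lemma~\ref{lem:alpha}(2), $H$ is a sum of functionals on the quotients $\Pi_{\sigma,\chi}$. Such a functional is non-zero exactly when $L'(\frac12,\sigma,\chi)\ne0$. The quotients are irreducible and pairwise non-isomorphic. So $C_c^\infty(\B_f^1)$ maps onto the direct sum of those with non-zero derivative, and no non-zero submodule of this sum is killed by $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:relation}]
Every term of the formula for $H(h\varphi)$ vanishes. So the sum of the archimedean $i_w(h\varphi)$ is the negative of the sum of the finite ones. By Lemma~\ref{lem:green}, each finite one is computed from rational intersection numbers and from the representation $V$, which is defined over $\overline\Q$. It is therefore an algebraic multiple of the logarithm of the residue characteristic.
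\end{proof}

\chapter{Examples}

We first test the constant against the classical formula. Then we write out a case of a self-intersection over a totally real field.

\section{The formula of Gross and Zagier}

Our proof also gives the formula of the Theorem in weight two, for good $\Phi$. Let $F=\Q$ and $E=\Q(\sqrt{-D})$, where $D>3$ is a prime congruent to $3$ modulo $4$, and let $h_E$ be the class number. Let $N$ be a prime which splits in $E$. Take for $\varphi$ the characteristic function of the norm one elements of an Eichler order of level $N$ containing $O_E$. Then $Z(\varphi)$ counts each point twice, because of $-1\in C(F)$. So the cuspidal part of $H(\varphi)$ is twice the height over $E$ of a Heegner point on $X_0(N)$.

For a newform $f$ of level $N$ and a class group character $\chi$ we have
\[
\alpha_D^\natural=D^{-1/2},\quad \alpha_N^\natural=N^{-1},\quad
L(1,\eta)=\frac{\pi h_E}{\sqrt D},\quad L(1,f,\ad)=\frac{8\pi^3(f,f)}{N}.
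\]
The pair therefore contributes
\[
\frac{\sqrt D\;L'(\frac12,f,\chi)}{8\pi^2\,h_E^2\,(f,f)}
\]
to the height of the point. This agrees with \cite[Theorem I.6.3]{GZ}.

\section{An unramified CM extension}

Let $F$ have even degree and discriminant $d_F$, and let $E/F$ be unramified at all finite places. Let $\mathfrak p$ be an inert prime, and let $\B$ be ramified at $\mathfrak p$ and at the real places. Take for $\varphi$ the characteristic function of the norm one elements of a maximal order containing $O_E$. Then $Z(\varphi)$ passes through every point of $\PP$.

The pairs that contribute are those which, up to a local twist, are unramified at each finite $v\ne\mathfrak p$, and consist of the Steinberg representation and the trivial character at $\mathfrak p$. For them $\beta=2$ and $\alpha_v^\natural=|\mathfrak d|_v^2$, with an extra factor $N_{\mathfrak p}^{-1}$ at $\mathfrak p$. Hence, for all weights other than weight two, including weights of mixed parity,
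\[
H(\varphi)=\frac{1}{4\,d_F^2\,N_{\mathfrak p}\,L(1,\eta)^2}\prod_{v\mid\infty}\frac{8\pi^3}{k_v-1}\;
\sum_{(\sigma,\chi)}\frac{L'(\frac12,\sigma,\chi)}{L(1,\sigma,\ad)} .
\]

\begin{thebibliography}{Liu26b}

\bibitem[BZ]{BZ} J.-F. Boutot and T. Zink, \emph{The $p$-adic uniformization of Shimura curves}, preprint, Bielefeld, 1995.

\bibitem[BEY]{BEY} J. H. Bruinier, S. Ehlen and T. Yang, \emph{CM values of higher automorphic Green functions for orthogonal groups}, Invent. Math. 225 (2021).

\bibitem[BLY]{BLY} J. H. Bruinier, Y. Li and T. Yang, \emph{Deformations of theta integrals and a conjecture of Gross--Zagier}, Forum Math. Sigma 13 (2025).

\bibitem[Bry]{Bry} J.-L. Brylinski, \emph{Heights for local systems on curves}, Duke Math. J. 59 (1989).

\bibitem[Cara]{Cara} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

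\bibitem[Car]{Car} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem[Dis]{Dis} D. Disegni, \emph{The universal $p$-adic Gross--Zagier formula}, Invent. Math. 230 (2022).

\bibitem[EW]{EW} Y. Elias and T. A. Wong, \emph{Heights of CM cycles and derivatives of $L$-series}, arXiv:1708.05820.

\bibitem[GW]{GW} W. T. Gan and X. Wan, \emph{Relative character identities and theta correspondence}, in: Relative Trace Formulas, Simons Symposia, Springer, 2021.

\bibitem[Gro]{Gro} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986).

\bibitem[GZ]{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem[JL]{JL} H. Jacquet and R. Langlands, \emph{Automorphic Forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[LaS]{LaS} J.-P. Labesse and J. Schwermer, \emph{Central morphisms and cuspidal automorphic representations}, J. Number Theory 205 (2019).

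\bibitem[Li]{Li} Y. Li, \emph{Algebraicity of higher Green functions at a CM point}, Invent. Math. 234 (2023).

\bibitem[LS]{LS} D. Lilienfeldt and A. Shnidman, \emph{Derivatives of Rankin--Selberg $L$-functions and heights of generalized Heegner cycles}, arXiv:2408.04375.

\bibitem[Liu11]{Liu11} Y. Liu, \emph{Arithmetic theta lifting and $L$-derivatives for unitary groups, II}, Algebra Number Theory 5 (2011).

\bibitem[Liu26a]{Liu26a} Y. Liu, \emph{Archimedean arithmetic Siegel--Weil formula for general weights over Shimura curves}, arXiv:2605.01646.

\bibitem[Liu26b]{Liu26b} Y. Liu, \emph{Motivic generating functions and $L$-derivatives of cohomological automorphic representations}, arXiv:2611.10478.

\bibitem[Mel]{Mel} A. Mellit, \emph{Higher Green's functions for modular forms}, thesis, Bonn, 2008.

\bibitem[PS]{PS} D. Prasad and R. Schulze-Pillot, \emph{Generalised form of a conjecture of Jacquet and a local consequence}, J. Reine Angew. Math. 616 (2008).

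\bibitem[Qiu]{Qiu} C. Qiu, \emph{Modularity and heights of CM cycles on Kuga--Sato varieties}, arXiv:2105.12561.

\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Wal]{Wal} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).

\bibitem[YZ]{YZ} X. Yuan and S. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).

\bibitem[YZZ]{YZZ} X. Yuan, S. Zhang and W. Zhang, \emph{The Gross--Zagier Formula on Shimura Curves}, Ann. of Math. Studies 184, Princeton, 2013.

\bibitem[Zha]{Zha} S. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997).

\bibitem[Zuc]{Zuc} S. Zucker, \emph{Locally homogeneous variations of Hodge structure}, Enseign. Math. 27 (1981).

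\end{thebibliography}
\end{document}
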